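\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\A}{\mathcal A(n,D,v_0)}

\title[Good coverings whose nerves are triangulations]
{Good coverings of Alexandrov spaces whose nerves are triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $n$-dimensional Alexandrov space has arbitrarily fine
good coverings, in the sense of Mitsuishi and Yamaguchi, whose nerves are
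homeomorphic to the space. In particular, these coverings by convex sets
have the optimal multiplicity $n+1$. In the non-collapsing case they exist
at every scale with uniform bounds, and their nerves are stable. The proof
uses power diagrams with several scales, and a fibration theorem for almost
affine maps, which we also establish.
\end{abstract}

\maketitle

\section{Introduction}

The nerve of a covering is a combinatorial model of the covered space.
Coverings by small balls were used in this way in the finiteness theorems
of Weinstein \cite{W} and of Grove and Petersen \cite{GP}. In an Alexandrov
space with curvature bounded below, small balls need not be convex, and
Mitsuishi and Yamaguchi \cite{MY1} found the following substitute.

A locally finite open covering of an Alexandrov space $M$ is \emph{good} if
each nonempty finite intersection $U$ of its members is a bounded domain
with three properties. It is \emph{convex}: it contains all minimal
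geodesics between its points. It is \emph{conical}: it is homeomorphic to
the tangent cone at a point $p\in U$. It is \emph{strongly Lipschitz
contractible} (SLC): it has a Lipschitz contraction to $p$ along which the
distance to $p$ does not increase.

The main theorems of \cite{MY1} say that every open covering has a good
refinement, that its nerve is homotopy equivalent to $M$, and that finitely
many nerves suffice for the class $\A$ of $n$-dimensional spaces with
curvature $\ge-1$, diameter $\le D$ and volume $\ge v_0$. The homotopy
equivalence was made Lipschitz in \cite{MY2}. Fujioka, Mitsuishi and
Yamaguchi \cite[Theorem 4.1]{FMY} then constructed good coverings of the
spaces in $\A$ at every small scale, with multiplicity at most a constant
$C(n,D,v_0)$. In all these results the nerve recovers only the homotopy
type, and its dimension may be much larger than $n$.

We show that the nerve can recover the space itself.

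\begin{theorem}\label{thm:main}
Let $M$ be an $n$-dimensional Alexandrov space, possibly noncompact and
with boundary. Every open covering of $M$ is refined by a good covering
$\mathcal U$ such that
\begin{enumerate}
\item the nerve of $\mathcal U$ is homeomorphic to $M$;
\item each point of $M$ lies in at most $n+1$ members of $\mathcal U$.
\end{enumerate}
\end{theorem}

In the non-collapsing case the construction is uniform over all spaces and
all scales.

\begin{theorem}\label{thm:uniform}
There is $C=C(n,D,v_0)$ such that, for every $0<\e\le1$, each $M\in\A$ has
a good covering $\mathcal U$ with the following properties.
\begin{enumerate}
\item The nerve of $\mathcal U$ is homeomorphic to $M$.
\item Each member has diameter $\le\e$, and each ball of radius $\e/C$ is
contained in a member.
\item Each member meets at most $C$ others, and
$\#\mathcal U\le C\e^{-n}$.
\end{enumerate}
\end{theorem}

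The stability theorem \cite[Theorem 1.2]{MY1} improves accordingly.

\begin{theorem}\label{thm:stable}
There are $\e_0=\e_0(n,D,v_0)>0$, spaces $M_1,\dots,M_N\in\A$ and finite
$n$-dimensional simplicial complexes $K_1,\dots,K_N$ such that
\begin{enumerate}
\item each $M\in\A$ satisfies $d_{GH}(M,M_i)<\e_0$ for some $i$;
\item for any such $M$ and $i$, the space $M$ is homeomorphic to $|K_i|$
and has a good covering with nerve isomorphic to $K_i$.
\end{enumerate}
\end{theorem}

\begin{remark}
The number $n+1$ is optimal because $M$ has covering dimension $n$, and the
order $\e^{-n}$ is optimal by volume comparison. Theorem \ref{thm:main}
implies that $M$ is triangulable, a question recorded in
\cite[\S1.4]{F}. Lebedeva's recent preprint \cite{L} on bi-Lipschitz
stability strengthens the Lipschitz homotopy stability of \cite{MY2,FMY}
in a different direction, and is not used here. We do not claim that our
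homeomorphisms are bi-Lipschitz. Unlike \cite{FMY}, we do not estimate the
Lipschitz constants of the contractions.
\end{remark}

For the proof, we cover $M$ by approximate balls which are almost conical
about their centers. They are chosen in generations of rapidly decreasing
radii, starting where the volume ratio is smallest. Seen from one ball, the
balls of older generations look like half-spaces, and so do the bisectors
with balls of the same generation. The cells of the resulting power diagram
are therefore almost convex, and we thicken them to convex sets. A suitable
choice of weights puts the diagram in general position, uniformly in the
number of generations. Then each face is a cone over its boundary, and this
identifies $M$ with the nerve. The last step needs a fibration theorem
(Theorem \ref{thm:fib}) for maps which need not satisfy Perelman's obtuse
angle condition.

Several ideas are borrowed. The passage from the faces of a diagram to its
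nerve follows Edelsbrunner and Shah \cite{ES}. The choice of weights is
modeled on sliver exudation \cite{CDEFT}; see \cite{BDG} for Delaunay
triangulations of manifolds. Pinched volume ratios and cone splitting are
used as in quantitative stratification \cite{CN}. The construction of
strictly concave functions and the downward induction in the fibration
theorem go back to Perelman \cite{P}.

Section \ref{sec:pre} collects background material. In Section
\ref{sec:flat} we introduce almost affine maps and state the fibration
theorem. Section \ref{sec:power} treats general position. Theorem
\ref{thm:main} is proved in Section \ref{sec:exist}, and Theorems
\ref{thm:uniform} and \ref{thm:stable} in Section \ref{sec:stab}. The
fibration theorem is proved in Section \ref{sec:app}, which is independent
of Sections \ref{sec:power}--\ref{sec:stab}.

\section{Preliminaries}\label{sec:pre}

We refer to \cite{BGP,Pt1} for Alexandrov geometry. The dimension $n\ge1$
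is fixed, and all constants may depend on it. As in \cite{MY1}, curvature
need only be bounded below locally. We write $U(p,r)$, $B(p,r)$ and
$S(p,r)$ for open balls, closed balls and spheres, and $d_A$ for the
distance from $A$. The \emph{slope} of a function is
$|df|(x)=\limsup_{y\to x}|f(y)-f(x)|/|xy|$.

\subsection{Cones and conical scales}\label{ss:cones}

The notation $(M_i,p_i)\to(X,o)$ always means pointed Gromov--Hausdorff
convergence in which $\dim X=n$, and $M_i$ has curvature $\ge-\kappa_i$ on
$U(p_i,1/\kappa_i)$ with $\kappa_i\downarrow0$. Thus $X$ is nonnegatively
curved. Write $X=\R^m\times Y$ with $m$ maximal and $o=(0,o_Y)$. A function
on $X$ is \emph{affine} if it is an affine function of the first factor.

Suppose that $X$ is a Euclidean cone with vertex $o$. Then $Y$ is a cone.
Any other vertex of $X$ lies on a line through $o$, and hence in
$\R^m\times\{o_Y\}$. Put $\Pi(y,z)=(y,|o_Yz|)\in\R^{m+1}$, omitting the last
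coordinate if $Y$ is a point. We call $f=F\circ\Pi$ \emph{smooth} if $F$ is
smooth and even in this extra coordinate, and we put
$\nabla f=(\nabla F)\circ\Pi$. Since $\Pi$ is a submetry onto its image,
$|df|=|\nabla f|$. A \emph{quadratic} function is the sum of a multiple of
$d_o^2$ and an affine function. For instance, $d_q^2-d_o^2$ is affine for
every vertex $q$. If the gradient of a quadratic function vanishes at $x$,
then $x$ is a global maximum or minimum.

Where the curvature is $\ge\kappa$, let $\theta(x,r)$ be the ratio of
$\vol B(x,r)$ to the volume of an $r$-ball in the $n$-dimensional model
space of curvature $\kappa$. For small $r$ it is continuous in $x$ and
non-increasing in $r$. The \emph{density}
$\theta(x)=\lim_{r\to0}\theta(x,r)\in(0,1]$ is lower semicontinuous and
does not depend on $\kappa$.

Fix $v>0$ and a metric inducing the pointed Gromov--Hausdorff topology. A
pair $(p,r)$ is \emph{$\delta$-conical} (with respect to $v$) if
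$r^{-1}M$ has curvature $\ge-\delta$ on $U(p,1/\delta)$, and $(r^{-1}M,p)$
is $\delta$-close to an $n$-dimensional nonnegatively curved cone $(X,o)$
with vertex $o$ and $\theta(o)\ge v$. These cones form a compact family. If
$(M_i,p_i)$ converges to one of them, volume comparison gives $\theta>v/2$
on $U(p_i,R)$ for each $R$ and all large $i$.

\begin{lemma}\label{lem:pinch}
For each $\delta>0$ there is $\nu=\nu(v,\delta)\in(0,\delta)$ with the
following property. Suppose that the curvature is $\ge\kappa$ on $U(p,1)$,
where $\kappa\le-1$, and that $r\le\nu^2/\sqrt{|\kappa|}$. If
\[
\theta(p,r/\nu)\ge v\quad\text{and}\quad
\theta(p,\nu r)\le\theta(p,r/\nu)+\nu,
\]
then $(p,r)$ is $\delta$-conical.
\end{lemma}

\begin{proof}
Rescale a sequence of counterexamples with $\nu\to0$ by $1/r$. By volume
convergence \cite[10.8]{BGP}, a subsequence converges to a space $(X,o)$ in
which the Euclidean volume ratio of $B(o,R)$ is independent of $R$ and at
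least $v$. Such a space is a cone with vertex $o$ by \cite{DG}, which
applies to Alexandrov spaces by \cite{Pt2}. This is a contradiction.
\end{proof}

\subsection{Concave functions}

A locally Lipschitz function is \emph{$\lambda$-concave} if $f''\le\lambda$
along unit speed minimal geodesics, and \emph{strictly concave} if this
holds with $\lambda<0$. When $\partial M\ne\emptyset$, we always impose
the condition on the extension of $f$ to the double of $M$. We use the
following case of \cite[Theorem 1.4]{MY1}.

\begin{theorem}[\cite{MY1}]\label{thm:MY}
Let $f$ be strictly concave on $U(p,10r)$, with
$\{f\ge0\}\subset U(p,3r)$. If $\{f>0\}$ is nonempty, it is a convex,
conical SLC domain.
\end{theorem}

Every minimal geodesic extends to a \emph{quasigeodesic}
$\gamma:\R\to M$. Quasigeodesics are $1$-Lipschitz, and $\lambda$-concave
functions are $\lambda$-concave along them \cite[\S5]{Pt1}. If
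$\partial M\neq\emptyset$, we use the projections of quasigeodesics of the
double.

An \emph{admissible} function is a finite sum
$f=\sum\varphi_\alpha(d_{A_\alpha})$, where the sets $A_\alpha$ are compact
and the $\varphi_\alpha$ are smooth, concave and non-decreasing, with
$\|f\|:=\sum\sup\varphi_\alpha'<\infty$. It is $\|f\|$-Lipschitz on $M$ and
semiconcave away from the $A_\alpha$. There its $\lambda$-concavity can be
checked in $M$ itself, because a minimal geodesic of the double projects to
a concatenation of at most three minimal geodesics. A \emph{lift} of $f$ to
a nearby space is obtained by replacing the $A_\alpha$ by nearby compact
sets.

Near any point, Perelman's averaging construction \cite[3.6]{P} gives a
strictly concave admissible function. Under non-collapsing convergence its
lifts are uniformly strictly concave on a ball of fixed radius; see
\cite[\S4]{K1} and \cite[\S3]{FMY}. We need the following consequence
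(compare \cite[Lemma 3.1]{F}).

\begin{lemma}\label{lem:approx}
Let $(X,o)$ be a cone as above, let $f$ be $-d_o^2$ or an affine function,
and let $\eta>0$. There are $c>0$ and an admissible function $\bar f$, with
defining sets outside $B(o,101)$, such that
\begin{enumerate}
\item $|\bar f-f|<\eta$ on $B(o,100)$;
\item $\|\bar f\|\le300$ if $f=-d_o^2$, and $\|\bar f\|\le|\nabla f|+1$ if
$f$ is affine;
\item whenever $(M_i,p_i)\to(X,o)$, the lifts of $\bar f$ are
$(-c)$-concave on $U(p_i,100)$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dilating Perelman's function, we obtain an admissible function $\beta$ with
defining sets outside $B(o,101)$ whose lifts are $(-1)$-concave on
$U(p_i,100)$. Choose $\sigma>0$ small, and then $R$ large. If $f=-d_o^2$,
put
\[
\bar f=\chi(d_{S(o,R)})+\sigma\beta,
\]
where $\chi$ is smooth and concave, $0\le\chi'\le250$, and
$\chi(t)=-(R+\sigma-t)^2$ on $[R-101,R]$. Note that $d_{S(o,R)}=R-d_o$ on
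$B(o,R)$. If $f$ is affine, put
$\bar f=f(o)+|\nabla f|(d_a-R)+\sigma\beta$, where $a$ is at distance $R$
from $o$ in the direction $-\nabla f$; the middle term is omitted if $f$ is
constant. In both cases the lifts of $\bar f-\sigma\beta$ are
$O(1/R)$-concave, so we can take $c=\sigma/2$.
\end{proof}

An \emph{$\eta$-paraboloid} at $(p,r)$ is an admissible function $h$ on
$r^{-1}M$ with $\|h\|\le300$ and with defining sets outside the ball
$U(p,100)$ of $r^{-1}M$, such that $h$ is strictly concave and
$|h+d_p^2|\le\eta$ on this ball. Lemma \ref{lem:approx} and compactness
give

\begin{corollary}\label{cor:parab}
For each $\eta>0$ there is $\delta=\delta(v,\eta)>0$ such that every
$\delta$-conical pair has a $(-\delta)$-concave $\eta$-paraboloid.
\end{corollary}

\subsection{Topological submersions}

A compact pair $(\Delta,\partial\Delta)$ is a \emph{closed cone} if it is
homeomorphic to the compact cone over $\partial\Delta$ together with its
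base. The cone over the empty set is a point. A metrizable space is a
$d$-dimensional \emph{MCS-space} if each point has a neighborhood pointed
homeomorphic to the open cone over a compact $(d-1)$-dimensional MCS-space.
Here the link is empty exactly when $d=0$. By induction on $d$, a closed
cone over a compact MCS-space is an MCS-space.

Let $\pi:E\to T$ be a continuous map from a locally compact metrizable
space to a product of intervals, and put $E_t=\pi^{-1}(t)$. A \emph{product
chart} around a compact set $A\subset E_t$ is an open embedding
$N\times T'\to E$ over $T'$ which is the inclusion on $N\times\{t\}$. Here
$N\subset E_t$ and $T'\subset T$ are open neighborhoods of $A$ and $t$. We
call $\pi$ an \emph{MCS-submersion} if its fibers are MCS-spaces and every
point has a product chart. We use three known results.

\begin{theorem}[{\cite[5.4, 6.9, 6.14]{S}, see \cite[\S4]{K2}}]
\label{thm:S}
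The homeomorphism group of a compact MCS-space is locally contractible. If
$\pi$ is an MCS-submersion, every compact set $A'\subset E_t$ has a product
chart. It can be chosen to agree near $A\times\{t\}$ with a given product
chart around a compact set $A\subset A'$. In particular, a proper
MCS-submersion is a fiber bundle.
\end{theorem}

\begin{theorem}[\cite{DH}]\label{thm:DH}
Let $\pi$ be a continuous map of a compact metric space onto a
finite-dimensional cube. Suppose that $\pi$ is \emph{completely regular}:
for each $t_1$ and $\rho>0$, the fiber over $t_1$ is mapped onto the fiber
over any sufficiently close $t$ by a homeomorphism moving points by less
than $\rho$. If the homeomorphism group of a fiber is locally contractible,
then $\pi$ is a fiber bundle.
\end{theorem}

For admissible functions $f=\sum\varphi_\alpha(d_{A_\alpha})$ and
$g=\sum\psi_\beta(d_{B_\beta})$, put
$\langle f,g\rangle_x=\sum\varphi_\alpha'\psi_\beta'\cos\omega_{\alpha\beta}$,
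where $\omega_{\alpha\beta}$ is the least angle between minimal geodesics
from $x$ to $A_\alpha$ and to $B_\beta$.

\begin{theorem}[\cite{P}]\label{thm:P}
Let $f_0,\dots,f_k$ be admissible, and let $x$ lie outside their defining
sets. Suppose that $\langle f_j,f_l\rangle\le-c<0$ near $x$ for $j\ne l$,
and that all $f_j$ have positive derivative in some common direction at
$x$. Then $(f_0,\dots,f_k)$ is an MCS-submersion to $\R^{k+1}$ near $x$. In
particular, it is open near $x$.
\end{theorem}

\begin{lemma}\label{lem:pair}
Let $\phi:E\to\R$ be continuous, $\Delta=\{\phi\ge0\}$ and
$\partial\Delta=\{\phi=0\}$. Suppose that $\pi|_\Delta$ is proper, $\pi$ is
an MCS-submersion near $\Delta$, and $(\pi,\phi)$ is an MCS-submersion near
$\partial\Delta$. Then $(\Delta,\partial\Delta)$ is a locally trivial
bundle of pairs over $T$.
\end{lemma}

\begin{proof}
A product chart of $(\pi,\phi)$ around the compact set $\partial\Delta_t$
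gives a product chart of $\pi$ around it which preserves $\phi$. Extend it
to a chart around $\Delta_t$ by Theorem \ref{thm:S}. After shrinking, this
chart preserves the sign of $\phi$ everywhere. By properness its image
contains $\Delta_{t'}$ for $t'$ near $t$.
\end{proof}

\section{Almost affine maps}\label{sec:flat}

\subsection{Flat functions}

\begin{definition}
A Lipschitz function $f$ on an open set $V\subset M$ is
\emph{$(\e,\ell)$-flat} if $(f\circ\gamma)'$ has essential oscillation
$\le\e$ on $I$ whenever $\gamma$ is a quasigeodesic and $I$ is an interval
of length $\le\ell$ with $\gamma(I)\subset V$.

A map $g:V\to\R^k$ is a \emph{$(\Lambda,\e,\ell)$-map} if, for every unit
vector $a\in\R^k$, the function $a\cdot g$ is $(\e,\ell)$-flat and
$\Lambda^{-1}\le|d(a\cdot g)|\le\Lambda$ on $V$.
\end{definition}

Put $s(f,x,t)=t^{-1}\max_{B(x,t)}(f-f(x))$. If $f$ is $(\e,\ell)$-flat,
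$B(x,t)\subset V$ and $2t\le\ell$, then
\begin{equation}\label{eq:slope}
\bigl|\,s(\pm f,x,t)-|df|(x)\,\bigr|\le\e .
\end{equation}
Indeed, a minimal geodesic from $x$ to a maximum point shows that
$|df|(x)\ge s-\e$. Conversely, extend a short minimal geodesic $xy$ to a
quasigeodesic on $[-t,t]$ with $x$ at time $0$. At one of its ends, the
value of $\pm f$ exceeds the value at $x$ by at least
$(|f(y)-f(x)|/|xy|-\e)t$.

Let $g$ be a $(\Lambda,\e,\ell)$-map with $\e\le1/(4\Lambda)$, and let
$B(x,R)\subset V$. If $2\Lambda|g(x)-b|<R$, then
\begin{equation}\label{eq:open}
d_{g^{-1}(b)}(x)\le2\Lambda|g(x)-b|.
\end{equation}
To see this, minimize $|g-b|+d_x/(2\Lambda)$ on $B(x,R)$. A minimum point
$y$ satisfies $|xy|\le2\Lambda|g(x)-b|$. If $g(y)\neq b$, we get a smaller
value by applying \eqref{eq:slope}, with small $t$, to the component of $g$
in the direction $b-g(y)$.

Let $(M_i,p_i)\to(X,o)$. A convergent sequence of uniformly Lipschitz
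functions $f_i$ on $U(p_i,R)$ is \emph{tame} if for each $\e>0$ there is
$\ell>0$ such that $f_i$ is $(\e,\ell)$-flat for all large $i$. A sequence
of maps is tame if its components are.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item A smooth function of finitely many tame sequences is tame. So is a
linear combination with convergent coefficients.
\item If $f_i\to f$ is tame and $x_i\to x\in U(o,R)$, then
$|df_i|(x_i)\to|df|(x)$.
\item Let $f_i,f_i^*$ be uniformly bounded and $\lambda_i$-concave on
$U(p_i,R)$, with $\lambda_i\ge0$ bounded and $f_i+f_i^*\to0$ uniformly. On
each smaller ball, the $f_i$ are uniformly Lipschitz and
$(\lambda_i\ell+o(1),\ell)$-flat for every $\ell$.
\item If $f_i\to f$ have uniformly bounded slopes and are
$(o(1),R)$-flat on $U(p_i,R)$ for every $R$, then $f$ is affine.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is the chain rule. (2) follows from \eqref{eq:slope}, because
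$s(\pm f_i,x_i,t)\to s(\pm f,x,t)$ for fixed $t$, and
$|df|(x)=\limsup_{t\to0}\max_\pm s(\pm f,x,t)$.

(3) Follow a quasigeodesic for a fixed time in both directions. Concavity
then bounds the derivative of $f_i$ along it. If $|f_i+f_i^*|\le\e_i^2$,
the same argument with time $\e_i$ gives
$|(f_i+f_i^*)'|\le(2+\lambda_i)\e_i$. On an interval of length $\ell$, the
derivatives of $f_i$ and $f_i^*$ increase by at most $\lambda_i\ell$. Hence
they also decrease by at most $\lambda_i\ell+o(1)$.

(4) By \eqref{eq:slope}, $s(\pm f,x,t)$ depends neither on the sign nor on
$t$. Letting $t\to\infty$, we see that it is a constant $\lambda$
independent of $x$. So $f$ is $\lambda$-Lipschitz, and there are rays from
$o$ along which $f$ and $-f$ grow at rate $\lambda$. If $\lambda>0$, they
form a line, and $X$ splits along it. The Lipschitz bound then forces
$f-f(o)$ to be $\lambda$ times the coordinate of the splitting.
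\end{proof}

Suppose that $X$ is a cone with vertex $o$. By (3) and Corollary
\ref{cor:parab}, the sequence $d_{p_i}^2$ is tame. So is, on smaller balls,
every sequence of concave functions converging to $-d_o^2$.

\subsection{The fibration theorem and conical faces}

The next two results are proved in Section \ref{sec:app}.

\begin{theorem}\label{thm:fib}
There is $\e=\e(k,v,\Lambda)>0$ with the following property. Let
$V\subset M$ be open with $\theta>v$ on $V$. Let $g_t:V\to\R^k$ be a
continuous family of $(\Lambda,\e,\ell)$-maps, parametrized by a
finite-dimensional cube $T$. Then the projection
\[
\pi:E=\{(x,t)\in V\times T\mid g_t(x)=0\}\to T
\]
is an MCS-submersion whose nonempty fibers have dimension $n-k$.
\end{theorem}

Applied to the family $g-t$, the theorem shows that a single
$(\Lambda,\e,\ell)$-map $g$ is an MCS-submersion.

\begin{proposition}\label{prop:cone}
Let $(M_i,p_i)\to(X,o)$, where $X$ is a cone with vertex $o$. Let
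$g_i\to g$ and $\phi_{\alpha,i}\to\phi_\alpha$, $0\le\alpha\le N$, be tame
on $U(p_i,5)$. Suppose that $g:X\to\R^k$ and $\phi_1,\dots,\phi_N$ are
affine, and that $\phi_0=w-d_o^2$ with $4\le w\le5$. Suppose further that
$\{g=0,\ \min_\alpha\phi_\alpha\ge0\}$ is nonempty, and that at each of its
points the components of $g$ and the $\phi_\alpha$ vanishing there have
linearly independent gradients. Then, for large $i$,
\[
\{g_i=0,\ \min_\alpha\phi_{\alpha,i}\ge0\}
\quad\text{is a closed cone over}\quad
\{g_i=0,\ \min_\alpha\phi_{\alpha,i}=0\}.
\]
\end{proposition}

\section{Power diagrams in general position}\label{sec:power}

\subsection{Systems of balls}

A \emph{system} in $M$ consists of a finite or infinite sequence of finite
sets $P_j\subset M$, called \emph{generations}, and radii
$\frac1{100}\ge r_1>r_2>\cdots$ such that $P_j$ is $r_j$-separated. A
generation of smaller index is \emph{older}. The elements of the disjoint
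union of the $P_j$ are the \emph{centers}, and they are enumerated
generation by generation. A center $p\in P_j$ has radius $r_p=r_j$. It
comes with a weight $w_p\in[4,5]$ and a $\frac1{100}$-paraboloid $h_p$ at
$(p,r_p)$. Put
\[
u_p=r_p(w_p+h_p)\ \text{ on }U(p,100r_p),\qquad
u_p=-\infty\ \text{ elsewhere}.
\]
Then $u_p$ is $300$-Lipschitz on $U(p,100r_p)$, and
\begin{equation}\label{eq:size}
u_p\ge2r_p\ \text{ on }B(p,r_p),\qquad
\{u_p\ge-r_p\}\subset U(p,3r_p).
\end{equation}

A \emph{neighbor} of $p$ is a center $q\ne p$, of the same or an older
generation, such that $u_q\ge-r_p$ somewhere on $B(p,4r_p)$. Then
$|pq|\le7r_q$, so $u_q$ is finite on $U(p,50r_p)$. We put
\[
\phi_{pq}=
\begin{cases}
-u_q&\text{if $q$ is older than $p$},\\
u_p-u_q&\text{if $q$ is in the generation of $p$}.
\end{cases}
\]

\begin{definition}
Fix $v>0$, and let $\delta\le\frac1{100}$. A center $p$ is
\emph{$\delta$-accurate} if $(p,r_p)$ is $\delta$-conical, $h_p$ is a
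$\delta$-paraboloid, and every older center $q$ satisfies
$r_p\le\delta r_q$ and $u_q(p)\le r_p$.

Let $\mathcal L_p$ consist of the functions $0$, $\pm u_q$ and
$u_q-u_{q'}$, where $q,q'$ are neighbors preceding $p$ in the enumeration.
For $\mathcal F\subset\mathcal L_p$, let $N(\mathcal F)$ be the common zero
set of $\mathcal F$ in $B(p,4r_p)$. We call $p$ \emph{generic} if
\begin{equation}\label{eq:generic}
\Bigl|\max_{N(\mathcal F)}(u_p-f)\Bigr|\ge\mu r_p,\qquad
\Bigl|\min_{N(\mathcal F)}(u_p-f)\Bigr|\ge\mu r_p
\end{equation}
whenever $f\in\mathcal L_p$ and $N(\mathcal F)\neq\emptyset$.
\end{definition}

The constant $\mu>0$ depends only on $n$, and is chosen as follows. By
volume comparison, an accurate center has at most $N_0(n)$ neighbors in its
own generation. Each inequality in \eqref{eq:generic} excludes an interval
of length $2\mu$ for $w_p$, and $\mathcal L_p$ does not depend on $w_p$. We
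take $\mu$ so small that some $w_p\in[4,5]$ makes $p$ generic whenever at
most $N_0+n$ neighbors precede $p$.

\subsection{Limit models}

Consider a sequence of systems, with a center $p$ and a fixed number of its
neighbors in each. Suppose that all of them are $\delta$-accurate with
$\delta\to0$. We suppress the index of the sequence. Divide the metric and
the functions $u_q$ by $r_p$. Along a subsequence, the spaces based at $p$
converge to a cone $(X,o)$, and these functions converge tamely on
$U(p,20)$. We call the limit the \emph{model at $p$}, and keep the same
letters in it.

There are two kinds of limit functions. If $q$ is in the generation of $p$,
it converges to a vertex of $X$, and the limit is $w_q-d_q^2$. If $q$ is
older, the definitions give
\begin{equation}\label{eq:old}
|u_q(p)|\le1201\,r_p .
\end{equation}
Moreover $u_q$ is tame at the scale $r_q$, and $r_p/r_q\to0$. So the limit
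is affine by Lemma \ref{lem:tame}(4). Thus in the model all $u_q$ are
quadratic and all $\phi_{pq}$ are affine.

Along a sequence, we call functions $f_1,\dots,f_k$ \emph{independent} at
points $x$ if, for some $c>0$, eventually $|d(\sum a_jf_j)|(x)\ge c|a|$ for
all $a\in\R^k$. This notion does not change when the metric and the
functions are rescaled together. By Lemma \ref{lem:tame}(2), in a model it
means that the limit gradients are linearly independent.

\begin{lemma}[General position lemma]\label{lem:general}
In a sequence of systems, let $A$ be a set of a fixed number of generic
$\delta$-accurate centers, where $\delta\to0$. Let $p$ be its last member.
Let $t\ge0$, and let $x$ be points such that $u_q(x)/r_p\to t$ for the
$q\in A$ in the generation of $p$, and $u_q(x)/r_p\to0$ for the older
$q\in A$.
\begin{enumerate}
\item If $t=0$, the functions $u_q$, $q\in A$, are independent at $x$.
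\item The functions $\phi_{pq}$, $q\in A\setminus\{p\}$, are independent at
$x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:size}, eventually $x\in U(p,3r_p)$ and the members of
$A'=A\setminus\{p\}$ are neighbors of $p$. We use induction on $\#A$, and
may pass to subsequences.

For (1), put $\mathcal F=\{u_q\mid q\in A'\}$ and $f=0$. The hypothesis of
(1) holds for $A'$, since the radii of its members are at least $r_p$. So
$\mathcal F$ is independent.

If all members of $A'$ are older than $p$, then (2) follows from (1) for
$A'$. Otherwise the last member $p'$ of $A'$ is in the generation of $p$.
Put $\mathcal F=\{\phi_{p'q}\mid q\in A'\setminus\{p'\}\}$ and $f=u_{p'}$.
Again $\mathcal F$ is independent by induction.

In both cases it suffices to show that $\mathcal F\cup\{u_p-f\}$ is
independent. In the model at $p$ all these functions vanish at $x$. If
their gradients are dependent, there is a linear combination $G$ of
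$\mathcal F$ such that the quadratic function $u_p-f-G$ vanishes at $x$
together with its gradient. It then has a constant sign on $X$, say
$\le0$. Along the sequence, this gives
\[
\limsup\ r_p^{-1}\max_{N(\mathcal F)}(u_p-f)\le0 .
\]
On the other hand, by Lemma \ref{lem:tame}(2), the estimate \eqref{eq:open}
applies to $\mathcal F$ on a ball of fixed rescaled radius about $x$. So
$N(\mathcal F)$ contains points converging to $x$, and the rescaled maximum
tends to $0$. This contradicts \eqref{eq:generic}. For the other sign, use
the minimum.
\end{proof}

\begin{proposition}\label{prop:faces}
There is $\eta=\eta(v)>0$ such that the following hold for each
$\eta$-accurate center $p$.
\begin{enumerate}
\item If its older neighbors are $\eta$-accurate and generic, there are at
most $n$ of them.
\item Suppose that $p$ and all its neighbors are $\eta$-accurate and
generic. Let $\sigma$ consist of $p$ and some of its neighbors. Suppose
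that at some point we have $u_p\ge0$, $\phi_{pq}\ge-\eta r_p$ for all
neighbors $q$, and $\phi_{pq}\le\eta r_p$ for $q\in\sigma\setminus\{p\}$.
Then the set
\begin{equation}\label{eq:face}
\{u_p\ge0,\ \ \phi_{pq}=0\ (q\in\sigma\setminus\{p\}),\ \
\phi_{pq}\ge0\ (\text{other neighbors }q)\}
\end{equation}
is a closed cone over the subset where one of the inequalities is an
equality. Each of its points is a limit of points at which $u_q>0$ for all
$q\in\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$.

(1) By \eqref{eq:old}, Lemma \ref{lem:general}(1) applies at $x=p$ to any
$n+1$ older neighbors. In the model at $p$ they give $n+1$ affine functions
with independent gradients, which is impossible.

(2) By (1), we can form the model at $p$ with all its neighbors. The
hypothesis shows that \eqref{eq:face} defines a nonempty subset of the
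model. Let $x$ be any point of it, and let $A$ consist of $p$ and the
neighbors with $\phi_{pq}(x)=0$. Lemma \ref{lem:general} applies to $A$ and
to points converging to $x$, with $t=u_p(x)$. The last member of $A$ is in
the generation of $p$, and replacing it by $p$ in Lemma
\ref{lem:general}(2) amounts to an invertible linear change. Hence the
gradients of the $\phi_{pq}$, $q\in A\setminus\{p\}$, are independent. If
$u_p(x)=0$, they are independent together with $\nabla u_p(x)$, by Lemma
\ref{lem:general}(1). Proposition \ref{prop:cone} now shows that
\eqref{eq:face} is eventually a closed cone.

Finally, take any sequence of points $y$ in the sets \eqref{eq:face}. Then
$u_q(y)\ge0$ for $q\in\sigma$. Those $u_q$ which vanish at $y$ are
independent by Lemma \ref{lem:general}(1). By \eqref{eq:open} they
eventually form an open map near $y$. So all $u_q$, $q\in\sigma$, are
positive at some points arbitrarily close to $y$. Thus both conclusions
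hold eventually, a contradiction.
\end{proof}

\begin{lemma}\label{lem:walls}
There is $\delta(v)\in(0,\eta]$ with the following property. If $p$ and its
neighbor $q$ are $\delta(v)$-accurate, there is an admissible function
$f_{pq}$, strictly concave on $U(p,100r_p)$, with $\|f_{pq}\|\le601$ and
\begin{equation}\label{eq:walls}
\phi_{pq}+\tfrac14\eta r_p\le f_{pq}\le\phi_{pq}+\eta r_p
\quad\text{on }U(p,10r_p).
\end{equation}
\end{lemma}

\begin{proof}
In the model of a sequence of counterexamples, $\phi_{pq}+\eta/2$ is an
affine $600$-Lipschitz function. Lemma \ref{lem:approx} gives a
contradiction.
\end{proof}

\section{Existence of good coverings and homeomorphism types}
\label{sec:exist}

Call a system \emph{complete} if the sets $\{u_p>0\}$ cover $M$, the balls
$B(p,3r_p)$ form a locally finite family, and for each generation there is
$v>0$ such that its centers and their neighbors are generic and
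$\delta(v)$-accurate with respect to $v$. We use this $v$, and
$\eta=\eta(v)$, for all centers $p$ of that generation. On $U(p,100r_p)$ put
\[
F_p=\min\{u_p,\ f_{pq}\mid q\text{ is a neighbor of }p\},\qquad
U_p=\{F_p>0\}\subset U(p,3r_p).
\]

\begin{proposition}\label{prop:nerve}
For a complete system, $\{U_p\}$ is a good covering whose nerve $K$ is
homeomorphic to $M$. The closed sets $\{F_p\ge0\}$ have the same nerve.
Here empty members are discarded.
\end{proposition}

\begin{proof}
Define the compact cells
\[
C_p=\{u_p\ge0,\ \ u_p\ge u_q\text{ for $q$ in the generation of $p$},\ \
u_q\le0\text{ for older }q\}.
\]
Only the neighbors of $p$ impose conditions here, and these conditions are
$\phi_{pq}\ge0$. By \eqref{eq:walls}, all $f_{pq}$ are positive on $C_p$.
Given $x\in M$, take the oldest generation in which some $u_p(x)$ is
positive, and in it a center $p$ maximizing $u_p(x)$. Then
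$x\in C_p\cap U_p$. So both families cover $M$.

For a finite set $\sigma$ of centers, write $C_\sigma$ and $U_\sigma$ for
the corresponding intersections, and let $p$ be the last member of
$\sigma$. If $U_\sigma\neq\emptyset$, then $\min_{q\in\sigma}F_q$ is
defined and strictly concave on $U(p,10r_p)$. By Theorem \ref{thm:MY}, the
covering $\{U_p\}$ is good.

Let $x\in C_p$. For $q\ne p$ of the same or an older generation, $x\in C_q$
holds exactly when $q$ is a neighbor of $p$ and $\phi_{pq}(x)=0$. Also, $x$
lies in a cell of a younger generation exactly when $u_p(x)=0$. Indeed, in
that case no $u_q$ of the same or an older generation is positive at $x$,
so the procedure above produces a younger cell. It follows that a nonempty
$C_\sigma$ is the set \eqref{eq:face}, and that its subset described in
Proposition \ref{prop:faces}(2) is $\bigcup_{\tau\supsetneq\sigma}C_\tau$.
Hence
\begin{equation}\label{eq:dual}
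C_\sigma\text{ is a closed cone over }
\bigcup_{\tau\supsetneq\sigma}C_\tau
\quad\text{whenever }C_\sigma\ne\emptyset .
\end{equation}
The last assertion of that proposition also gives
$C_\sigma\subset\overline{U_\sigma}$.

Conversely, suppose that $F_q(x)\ge0$ for all $q\in\sigma$. Then the
members of $\sigma\setminus\{p\}$ are neighbors of $p$. By
\eqref{eq:walls}, $\phi_{pq}(x)\ge-\eta r_p$ for every neighbor $q$. If
$q\in\sigma$ is older than $p$, then $\phi_{pq}(x)=-u_q(x)\le0$. If
$q\in\sigma\setminus\{p\}$ is in the generation of $p$, then $p$ is a
neighbor of $q$, and $\phi_{pq}(x)=-\phi_{qp}(x)\le\eta r_p$. Proposition
\ref{prop:faces}(2) shows that $C_\sigma\neq\emptyset$. So the sets $C_p$,
the sets $U_p$ and the sets $\{F_p\ge0\}$ have the same nerve $K$, which is
locally finite.

For $\sigma\in K$, let $\sigma^*$ be its dual cone in the barycentric
subdivision. It is the intersection of the dual cones of the vertices of
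$\sigma$, and it is a closed cone over
$\bigcup_{\tau\supsetneq\sigma}\tau^*$. Starting from the maximal
simplices, we construct compatible homeomorphisms $\sigma^*\to C_\sigma$.
Those already defined for $\tau\supsetneq\sigma$ give a homeomorphism of
the bases, which extends to the cones by \eqref{eq:dual}. Both families are
locally finite closed coverings, so together these maps form a
homeomorphism $|K|\to M$.
\end{proof}

It remains to construct complete systems. We describe how to add finitely
many generations so as to cover a compact set $Q$.

Let $\theta>v$ on $Q$, and let $\delta\le\delta(v)$. Suppose that a finite,
possibly empty, system is given, whose centers at distance $<1$ from $Q$
are generic and $\delta(v)$-accurate. By Corollary \ref{cor:parab} there is
$\delta'\le\delta$ such that $\delta'$-conical pairs have
$\delta$-paraboloids. Take $\nu=\nu(v,\delta')$ from Lemma \ref{lem:pinch},
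and let $\kappa\le-1$ be a lower curvature bound on the $1$-neighborhood of
$Q$. Choose any $r\le\nu^2/\sqrt{|\kappa|}$ which is at most $\delta$ times
each previous radius, and such that $\theta(\cdot,r/\nu)\ge v$ on $Q$. Put
\begin{equation}\label{eq:scales}
J=\lceil1/\nu\rceil,\qquad s_j=\nu^{2(j-1)}r,\qquad
\lambda=\eta(v)s_J/8 .
\end{equation}

We make $J$ steps. Let $W_j$ be the set of points of $Q$ at which all the
functions $u_q$ constructed before step $j$ are $\le\lambda$. At step $j$,
the new generation has radius $s_j$ and is a maximal $s_j$-separated subset
of
\[
W_j'=\{x\in W_j\mid\theta(x,\nu s_j)\le j\nu\}.
\]
We maintain the inequality
\begin{equation}\label{eq:density}
\theta(\cdot,s_j/\nu)>(j-1)\nu\quad\text{on }W_j,
\end{equation}
which is trivial for $j=1$. By \eqref{eq:density} and Lemma
\ref{lem:pinch}, $(p,s_j)$ is $\delta'$-conical for each new center $p$.
Choose a $\delta$-paraboloid there. Then $p$ is $\delta$-accurate, since
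$\lambda\le s_j$ and $\nu^2\le\delta$. By Proposition \ref{prop:faces}(1),
$p$ has at most $n$ older neighbors. So we can choose the new weights one
after another, making every new center generic. By \eqref{eq:size} and
maximality, $W_{j+1}$ is disjoint from $W_j'$. Since
$\nu s_j=s_{j+1}/\nu$, this gives \eqref{eq:density} for $j+1$.

As $\theta\le1\le J\nu$, the set $W_{J+1}$ is empty. Thus
\begin{equation}\label{eq:covered}
\max_pu_p>\lambda\quad\text{on }Q .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $x_0\in M$, and put $Q_l=B(x_0,l)\setminus U(x_0,l-1)$ for $l\ge1$.
Choose $v_1\ge v_2\ge\dots>0$ with $\theta>v_l$ on $Q_l$. Apply the
construction to $Q_1,Q_2,\dots$ in turn, with $v=v_l$ and
$\delta=\min\{\delta(v_l),\delta(v_{l+1})\}$. This is possible, because the
previous centers at distance $<1$ from $Q_l$ were chosen for $Q_{l-1}$, and
so are $\delta(v_l)$-accurate with respect to $v_l$. At each stage take $r$
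so small that every ball $B(x,3r)$ with $x\in Q_l$ lies in a member of the
given covering.

The resulting system is complete, and Proposition \ref{prop:nerve} gives a
good refinement with property (1). Its nerve has dimension $n$, which is
(2).
\end{proof}

\section{Uniformity and stability of the coverings}\label{sec:stab}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By volume comparison, there is $v=v(n,D,v_0)>0$ such that $\theta(x,s)>v$
for all $x\in M$ and $s\le1$, where $\kappa=-1$. Apply the construction
once, with $Q=M$, $\delta=\delta(v)$ and $r=\nu^2\e/10$. Proposition
\ref{prop:nerve} gives (1), and each $U_p$ has diameter $\le6r\le\e$.

By \eqref{eq:scales}, the numbers $J$, $s_J/\e$ and $\lambda/\e$ depend
only on $n,D,v_0$. There are $J$ generations, and each is $s_J$-separated.
So (3) follows from volume comparison.

Let $x\in M$. By \eqref{eq:covered}, there is an oldest generation in which
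some $u_p(x)$ exceeds $\lambda$. Choose $p$ in it maximizing $u_p(x)$. Then
$\phi_{pq}(x)\ge-\lambda$ for all neighbors $q$, so
$f_{pq}(x)\ge\eta s_J/4-\lambda=\lambda$. Hence $F_p(x)\ge\lambda$, and
$U(x,\lambda/601)\subset U_p$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Call an admissible function on $M\in\A$ \emph{stable} on a ball if its
lifts to all sufficiently close $M'\in\A$ are strictly concave on the
corresponding ball. Suppose that in Lemma \ref{lem:approx} the $M_i$ are
spaces of $\A$ rescaled by factors tending to infinity. Then the lifts of
$\bar f$ are stable for large $i$. Otherwise a diagonal choice of nearby
spaces would give another sequence converging to $X$ which violates Lemma
\ref{lem:approx}(3). The functions $h_p$ and $f_{pq}$ were obtained from
that lemma by compactness, and in our construction $r_p\le\delta'$. So,
after decreasing $\delta(v)$ and $\delta'$, we may take all of them stable
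on $U(p,100r_p)$.

Fix $M\in\A$ and a finite covering $\{U_p\}$ constructed in this way, with
nerve $K$. For $M'$ close to $M$, let $F_p'$ be the minimum of the lifts of
the functions defining $F_p$. The sets $U_p'=\{F_p'>0\}$ cover $M'$,
because $\max_pF_p\ge\lambda$ on $M$. They form a good covering by Theorem
\ref{thm:MY}. If $U_\sigma\ne\emptyset$, then $U_\sigma'\neq\emptyset$ for
$M'$ close to $M$. If $U'_\sigma\neq\emptyset$ along a sequence $M'\to M$,
then the sets $\{F_p\ge0\}$, $p\in\sigma$, have a common point, so
$\sigma\in K$ by Proposition \ref{prop:nerve}. Thus $\{U_p'\}$ has nerve
$K$ for all $M'$ in a neighborhood of $M$. By Perelman's stability theorem
\cite[1.1]{K2}, all $M'$ in a smaller neighborhood are homeomorphic to $M$,
and hence to $|K|$.

These neighborhoods cover the compact space $\A$. Choose $\e_0$ so that
every $\e_0$-ball lies in one of them, and cover $\A$ by finitely many
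$\e_0$-balls.
\end{proof}

\section{Appendix: a fibration theorem for almost affine maps}
\label{sec:app}

We prove Theorem \ref{thm:fib} by downward induction on $k$. We fix $v$,
and assume that $\theta>v$ on the domains of all $(\Lambda,\e,\ell)$-maps.

If $k>n$ and $\e$ is small, there are no such maps on nonempty sets.
Otherwise, blowing up a sequence of them and using Lemma \ref{lem:tame}, we
would get $k$ affine functions with independent gradients on an
$n$-dimensional space.

So let $k\le n$, and assume the theorem for $k+1$. Fix $\Lambda\ge2$ and
put $\e'=\e(k+1,v,2\Lambda)$. We shall prove the theorem for $k$ with any
$\Lambda'<\Lambda$ in place of $\Lambda$, which suffices. We write
\[
\Delta(g;z,r)=g^{-1}(0)\cap B(z,r),
\]
and regard this set as a pair with boundary $g^{-1}(0)\cap S(z,r)$.

\subsection{The radial direction}

Call $(g,z,r)$ \emph{adapted} if $(z,r)$ is $\delta_0$-conical, $g$ is a
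$(\Lambda,\delta_0,r/\delta_0)$-map $U(z,r/\delta_0)\to\R^k$, and
$|g(z)|\le\delta_0r$. The constant $\delta_0\le1/(10\Lambda)$ is fixed by
the next lemma. We also take it so small that $\delta_0$-conical pairs are
uniformly non-collapsed.

\begin{lemma}\label{lem:radial}
If $\delta_0$ is small enough, the following holds for every adapted triple
$(g,z,1)$. Let $\phi=1-d_z^2$, or more generally
$\phi=1+th-(1-t)d_z^2$, where $0\le t\le1$ and $h$ is a concave function
with $|h+d_z^2|\le\delta_0$ on $U(z,3)$. If $x\in U(z,2)$ and
$|g(x)|,|\phi(x)|\le\delta_0$, then $(g,\phi)$ is a
$(2\Lambda,\e',\delta_0)$-map on $U(x,\delta_0)$. Moreover, if $k<n$, then
$g^{-1}(0)$ meets $S(z,1)$.
\end{lemma}

\begin{proof}
A sequence of counterexamples with $\delta_0\to0$ subconverges to a cone
$(X,o)$. The maps converge tamely to $(g,1-d_o^2)$, where $g$ is affine and
$g(o)=0$. At a point $x$ with $g(x)=0$ and $|ox|=1$, the gradient of
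$d_o^2$ has length $2$ and is orthogonal to those of the components of $g$.
So every unit linear combination of the $k+1$ functions has slope in
$[\Lambda^{-1},\Lambda]$ at $x$. By tameness and Lemma \ref{lem:tame}(2),
the first assertion holds eventually, even on balls of a fixed radius. If
$k<n$, such a point $x$ exists, and \eqref{eq:open} applied to
$(g,1-d_z^2)$ gives the second assertion.
\end{proof}

The induction hypothesis now has two consequences.

\smallskip\noindent
(R1) Consider a continuous family of adapted triples $(g_t,z_t,r)$, and of
functions $\phi_t$ which after rescaling are as in Lemma \ref{lem:radial}.
Apply the theorem for $k+1$ to $(g_t,\phi_t-s)$, with parameters $(t,s)$.
It shows that $(\pi,\phi)$ is an MCS-submersion near $E\cap\{\phi=0\}$.
Hence so is $\pi$.

\smallskip\noindent
(R2) Suppose that $(g,z,\rho)$ is adapted for all $\rho$ in an interval
$I$. By (R1) and Theorem \ref{thm:S}, the restriction of $d_z$ to
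$g^{-1}(0)$ is a trivial bundle over $I$. If $I=[s,r]$, then
$\Delta(g;z,r)$ is $\Delta(g;z,s)$ with a collar attached. If $I=(0,r]$,
then $\Delta(g;z,r)$ is a closed cone with vertex $z$ over a compact
$(n-k-1)$-dimensional MCS-space.

\smallskip
By Lemma \ref{lem:pinch}, the last case applies, with small $r$, at every
zero $z$ of a $(\Lambda,\delta_0,\ell)$-map. So the zero sets of such maps
are $(n-k)$-dimensional MCS-spaces. It remains to find product charts.

\subsection{A map with a conical fiber}

The following argument is modeled on Perelman's canonical neighborhoods
\cite{P}. The limit space need not be a cone.

\begin{lemma}\label{lem:canonical}
There is $\delta_1\in(0,\delta_0/2)$ with the following property. Let
$(M_i,z_i)\to(X,o)$, where $(z_i,1)$ is $\delta_1$-conical, and
$\theta>v$ on $U(z_i,R)$ for each $R$ and all large $i$. Let $g:X\to\R^k$
be affine, with $|g(o)|\le\delta_1$ and
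$\Lambda^{-1}<|\nabla(a\cdot g)|<\Lambda$ for all unit vectors $a$. Then
there are uniformly Lipschitz maps $g_i'\to g$, with components
$(o(1),R)$-flat on $U(z_i,R)$ for every $R$, such that
$\Delta(g_i';z_i,1)$ is a closed cone for large $i$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:parab}, we can choose $\delta_1$ so that there are
$(-\delta_1)$-concave $(\delta_0/2)$-paraboloids $h_i$ at $(z_i,1)$.

Suppose that $k\ge1$. The map $g$ is a function of the coordinate $y$ of a
factor $\R^k$ of $X$, and it vanishes exactly where $y=y_0$, for some
$y_0$. Take unit vectors $e_0,\dots,e_k\in\R^k$ with $\sum e_j=0$ and
$\langle e_j,e_l\rangle=-1/k$ for $j\neq l$. Let $R_i\to\infty$ slowly, and
let $a_j\in M_i$ be lifts of the points $R_ie_j$ of the copy of $\R^k$
through $o$. Then
\[
b_j:=d_{a_j}-R_i+\langle e_j,y_0\rangle\longrightarrow
-\langle e_j,y-y_0\rangle .
\]
On bounded sets the $b_j$ are $o(1)$-concave. They are also
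$(o(1),R)$-flat there, by Lemma \ref{lem:tame}(3) and the analogous
functions for $-e_j$. The comparison angles $\tilde\angle a_jxa_l$ tend to
$\arccos(-1/k)$, uniformly for $x\in U(z_i,3)$. If $k=0$, we simply put
$b_0=0$.

Let $\tau_i\downarrow0$ slowly, and put $f_j=b_j+\tau_ih_i$. On $U(z_i,3)$,
for large $i$, we then have:
\begin{itemize}
\item each $f_j$ is strictly concave;
\item $\langle f_j,f_l\rangle\le-1/(2k)$ for $j\ne l$;
\item the concave function $\psi=\sum_{j=0}^kf_j/((k+1)\tau_i)$ satisfies
$|\psi+d_{z_i}^2|\le\delta_0$.
\end{itemize}
The last property uses $\sum b_j\to0$. Let $g_i'=L(f_1,\dots,f_k)$, where
$L$ is the invertible linear map for which $g_i'\to g$. These maps have the
required flatness, and $(g_i',z_i,1)$ is adapted for large $i$.

Let $F=\{g_i'=0\}\cap U(z_i,2)$. By \eqref{eq:open}, $F$ meets
$U(z_i,1/2)$. So $\psi|_F$ has a maximum point $c$, with $\psi(c)>-1$. The
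set $F'=F\cap\{\psi\ge-1\}$ is compact and lies in $B(z_i,1.1)$. On $F$ we
have $f_1=\dots=f_k=0$ and $f_0=(k+1)\tau_i\psi$. Hence $f_j(c)\ge f_j(x)$
for all $j$ and all $x\in F'$. If $x\neq c$, strict concavity shows that
all $f_j$ have positive derivative at $x$ in the direction of $c$. By
Theorem \ref{thm:P}, $\psi|_F$ is an MCS-submersion near $x$. Therefore $c$
is the only maximum point, and $F'\setminus\{c\}$ is a bundle over
$[-1,\psi(c))$. So $F'$ is a closed cone over $F\cap\{\psi=-1\}$.

Finally, apply (R1) and Lemma \ref{lem:pair} on $F\times[0,1]$ to
$\phi_t=1+t\psi-(1-t)d_{z_i}^2$. This identifies $F'$ with
$\Delta(g_i';z_i,1)$ as a pair.
\end{proof}

\subsection{Induction on the density}

\begin{proof}[Proof of Theorem \ref{thm:fib}]
Take $\nu=\nu(v,\delta_1)$ from Lemma \ref{lem:pinch}, and consider the
closed sets $Z_j=\{\theta\le1-j\nu\}$. We prove the following statement by
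induction on $j$.

\smallskip\noindent
$(A_j)$ \emph{For each $\Lambda'<\Lambda$ there is $\e\in(0,\delta_0]$ such
that, for every continuous family of $(\Lambda',\e,\ell)$-maps, $\pi$ has a
product chart at each $(p,t_0)\in E$ with $p\notin Z_j$.}

\smallskip\noindent
The statement $(A_0)$ is vacuous, and $(A_j)$ with $j\ge1/\nu$ is the
theorem. Note that $\nu$ does not depend on $j$, although $\e$ does. Assume
$(A_j)$, and fix $\Lambda'<\Lambda$.

\begin{assertion}\label{ass:gap}
The following holds if $\e$ is small enough. Let $(z,s)$ be
$\delta_1$-conical, let the curvature be $\ge-\e/s^2$ on $U(z,s/\e)$, and
let $g$ be a $(\Lambda',\e,s/\e)$-map on this ball. If
$|g(z)|\le\delta_1s$, and $|g|\ge\delta_1s/2$ on $Z_j\cap B(z,2s)$, then
$\Delta(g;z,s)$ is a closed cone.
\end{assertion}

To prove this, take counterexamples $(g_i,z_i)$ with $s=1$ and $\e\to0$. A
subsequence converges to an affine map $g$, to which Lemma
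\ref{lem:canonical} applies. Put $g_i^t=(1-t)g_i+tg_i'$ and fix
$\Lambda''\in(\Lambda',\Lambda)$. For large $i$ and all $t\in[0,1]$, Lemma
\ref{lem:tame} shows that $(g_i^t,z_i,1)$ is adapted and that $g_i^t$ is a
$(\Lambda'',o(1),1)$-map on $U(z_i,2)$. Since $g_i'-g_i\to0$, it has no
zero in $Z_j\cap B(z_i,2)$. By $(A_j)$, (R1) and Lemma \ref{lem:pair}, the
pair $\Delta(g_i;z_i,1)$ is homeomorphic to the closed cone
$\Delta(g_i';z_i,1)$. This contradiction proves the assertion.

Take $\e$ as in $(A_j)$ and Assertion \ref{ass:gap}, and let
$(p,t_0)\in E$ with $p\in Z_j\setminus Z_{j+1}$. For $z$ near $p$ and small
$\rho$, we have $\theta(z,\rho/\nu)>\max\{v,1-(j+1)\nu\}$. If also
$z\in Z_j$, then $\theta(z,\nu\rho)\le1-j\nu$. By Lemma \ref{lem:pinch},
there is $r>0$ such that
\[
(z,\rho)\text{ is $\delta_1$-conical for all }
z\in Z_j\cap B(p,r)\text{ and }0<\rho\le2r .
\]
We take $r$ so small that $10r/\e\le\ell$, the ball $U(p,10r/\e)$ lies in
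$V$, and the curvature on it is $\ge-\e/r^2$. Let $T'$ be a cubical
neighborhood of $t_0$ in $T$ on which $(g_t,p,r)$ is adapted. Put
$\Delta_t=\Delta(g_t;p,r)$. We claim that this family is completely regular
over $T'$.

Fix $t_1\in T'$. If $\Delta_{t_1}\cap U(p,r)$ misses $Z_j$, the family is
trivial near $t_1$ by $(A_j)$, (R1) and Lemma \ref{lem:pair}. Otherwise,
choose $z\in\Delta_{t_1}\cap U(p,r)\cap Z_j$. For each
$x\in\Delta_{t_1}\setminus\{z\}$, the triple $(g_t,z,|zx|)$ is adapted for
$t$ near $t_1$. By (R1), $\pi$ is an MCS-submersion near $(x,t_1)$. Fix a
small $\rho>0$ with $B(z,2\rho)\subset U(p,r)$. By (R1) and Lemma
\ref{lem:pair}, the sets $\Delta_t\setminus U(z,\rho)$, with their inner
and outer boundaries, form a trivial family near $t_1$.

We show that $\Delta(g_t;z,\rho)$ is a closed cone for all $t$ near $t_1$.
Let $z'$ minimize $|g_t|+\delta_1d_z/4$ on $Z_j\cap B(z,\rho)$, and put
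$s=|g_t(z')|/\delta_1$. Comparing with the value at $z$, we see that
$z'\to z$ and $s\to0$ as $t\to t_1$. For $y\in Z_j\cap B(z',2s)$,
minimality gives
\[
|g_t(y)|\ge\delta_1s-\delta_1|yz'|/4\ge\delta_1s/2 .
\]
If $s>0$, then $\Delta(g_t;z',s)$ is a closed cone by Assertion
\ref{ass:gap}. Whether or not $s>0$, it follows from (R2) that
$\Delta(g_t;z',\rho)$ is a closed cone. Now move the center from $z'$ to
$z$ along a minimal geodesic, keeping $g_t$ and $\rho$ fixed. For $t$ near
$t_1$ the triples remain adapted, since $2\delta_1<\delta_0$. By (R1) and
Lemma \ref{lem:pair}, $\Delta(g_t;z,\rho)$ is a closed cone.

Hence the homeomorphisms
$\Delta_{t_1}\setminus U(z,\rho)\to\Delta_t\setminus U(z,\rho)$ extend over
these cones. For $t$ near $t_1$, the extensions move points by at most
$2\rho$. This proves complete regularity. By (R2), $\Delta_{t_0}$ is a
compact MCS-space. Theorems \ref{thm:S} and \ref{thm:DH} show that the
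$\Delta_t$ form a fiber bundle over $T'$. This gives a product chart at
$(p,t_0)$ and proves $(A_{j+1})$.
\end{proof}

\subsection{Conical faces}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
We use the preceding results with $v=\theta(o)/2$. Lemma \ref{lem:tame}
gives the following principle. Suppose that a tame sequence of maps has a
smooth limit whose components have independent gradients on a compact set.
Then near this set the maps are eventually $(\Lambda,\e,\ell)$-maps, with
$\Lambda$ fixed and $\e$ as small as we wish. So Theorem \ref{thm:fib}
applies to them. The same holds uniformly for the linear interpolations
used below.

Fix a smooth probability density $\omega$ supported in $[-1,1]^{N+1}$. For
$\tau\ge0$ put
\[
m_\tau(y)=\int\min_\alpha(y_\alpha+\tau\xi_\alpha)\,\omega(\xi)\,d\xi .
\]
This function is concave, non-decreasing in each variable, within $\tau$ of
$m_0=\min$, and smooth for $\tau>0$. It commutes with adding the same
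constant to all variables. It is locally independent of the variables that
exceed $\min y+2\tau$. Write $\phi=(\phi_\alpha)$ and
$\phi_i=(\phi_{\alpha,i})$.

By the independence hypothesis, there is $c\in g^{-1}(0)$ with
$\min\phi(c)>0$. Choose $0<\tau_0<\min\{1,\min\phi(c)\}$ so small that, at
each point of $\{g=0,\ \min\phi\ge-\tau_0\}$, the components of $g$ and the
$\phi_\alpha$ with values $\le4\tau_0$ have independent gradients.

First we round the corners. Let $i$ be large and $0\le\tau\le\tau_0$.
Suppose that $g_i(x)=0$ and $m_\tau(\phi_i(x))=0$. Put
$I=\{\alpha\mid\phi_{\alpha,i}(x)\le4\tau_0\}$ and fix $\alpha_0\in I$. By
Theorem \ref{thm:fib}, $(\phi_{\alpha,i})_{\alpha\in I}$ is an
MCS-submersion on $g_i^{-1}(0)$ near $x$. Near $(x,\tau)$, the function
$m_\tau(\phi_i)$ involves only these variables, and
\[
\bigl((y_\alpha)_{\alpha\in I},\tau\bigr)\longmapsto
\bigl(m_\tau(y),(y_\alpha-y_{\alpha_0})_{\alpha\in I\setminus\{\alpha_0\}},
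\tau\bigr)
\]
is a local homeomorphism. So Lemma \ref{lem:pair} applies to
$m_\tau(\phi_i)$ on $g_i^{-1}(0)\times[0,\tau_0]$. The pair in the
proposition is therefore homeomorphic to the pair defined by $g_i=0$ and
$m_{\tau_0}(\phi_i)\ge0$.

Let $g_i'\to g-g(o)$ be given by Lemma \ref{lem:canonical}, for a suitable
$\Lambda$. Deform the equation and the inequality by three successive
linear interpolations:
\[
\bigl(g_i,\,m_{\tau_0}(\phi_i)\bigr)\ \leadsto\
\bigl(g_i,\,w-d_{p_i}^2\bigr)\ \leadsto\
\bigl(g_i',\,w-d_{p_i}^2\bigr)\ \leadsto\
\bigl(g_i',\,1-d_{p_i}^2\bigr).
\]
The sets so defined stay in $B(p_i,3)$. At each time $t$, the limit is a
pair $(g^t,\phi^t)$ in which $g^t$ is affine and surjective, and $\phi^t$
is a smooth concave function of the coordinates $\Pi$. Moreover $\phi^t$ is
positive at a point of $\{g^t=0\}$. In the three stages this point is $c$,
the dilate $(1-t)c$, and $o$, respectively. By concavity, the gradient of
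$\phi^t$ along $\{g^t=0\}$ does not vanish where $\phi^t=0$. So, for large
$i$, Theorem \ref{thm:fib} verifies the hypotheses of Lemma \ref{lem:pair}
throughout the deformation. The final pair is $\Delta(g_i';p_i,1)$, which
is a closed cone.
\end{proof}

\end{document}
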